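# Nonlinear Schrödinger Equations in Balls and on Liouville Tori: Quasi-periodic Solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nonlinear Schrödinger equations have time quasi-periodic solutions, with any number of frequencies, on spaces that are not homogeneous. In the unit disc this is done for the pure power equation, with no external parameter. In balls of any dimension and on Liouville tori it is done from every finite set of eigenfunctions, for almost every smooth potential.

**Contents**

1. Introduction and statement of the Theorems
2. The separation and genericity conditions
3. The first scale
4. The higher scales
5. Proof of the Theorems

## 1. Introduction and statement of the Theorems

We study the nonlinear Schrödinger equation (NLS)
$$i\partial_tu=Hu+|u|^{2p}u,\qquad H=-\Delta+V(x),\tag{1.1}$$
where $p\ge1$ is any integer and $V$ is smooth and real. The space $M$ is one of the following.

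**(B)** The closed unit ball of $\mathbb R^d$, $d\ge2$, with Dirichlet conditions. For $d\ge3$ all functions, including $V$, are taken axisymmetric, that is, $O(d-1)$ invariant. For $d=2$ no symmetry is imposed.

**(L)** A Liouville torus: $\mathbb T^2$ with the metric $(f_1(x)+f_2(y))(dx^2+\alpha^2dy^2)$. Each $f_j$ is smooth and positive, with exactly two critical points, both non-degenerate. The ratio $\alpha>0$ avoids a null set depending on $f_1,f_2$.

Let $\psi_1,\dots,\psi_b$ be orthonormal eigenfunctions of $H$, with eigenvalues $\omega^{(0)}_k$. The linear equation has the solutions
$$u^{(0)}=\sum_{k=1}^b a_ke^{-i\omega_k^{(0)}t}\psi_k .$$
On the standard torus, Wang [W] continued generic solutions of this form to the nonlinear equation. Her proof uses that the eigenvalues are the values of a quadratic form. We show that quasi-periodic motion persists without any such algebraic structure.

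### 1.1 The Fourier series in time

We look for $u=U(\omega t,x)$, with $U(\varphi,x)=\sum_{n\in\mathbb Z^b}u_n(x)e^{-in\cdot\varphi}$.

Say that $\psi_1,\dots,\psi_b$ *persist with density* $1-\epsilon'$ if, for all small $\delta$, there is a compact set $\mathcal G\subset(0,\delta]^b$ of measure at least $(1-\epsilon')\delta^b$ with the following property. For each $a\in\mathcal G$, (1.1) has a solution with $U\in C^\infty(\mathbb T^b\times M)$ and rationally independent $\omega$, such that, uniformly in $(t,x)$,
$$u=\sum_{k=1}^ba_ke^{-i\omega_kt}\psi_k+O(\delta^{5/2}),\qquad \omega=\omega^{(0)}+O(\delta^{2p}).$$

**Theorem 1.** *Let $M$ be the unit disc and $V=0$. Fix $p$, $b$, distinct integers $j_1,\dots,j_b$ and $\epsilon'>0$. Put $m_k=m+j_k$ and*
$$\psi_k=c_kJ_{m_k}(z_k|x|)\,e^{im_k\vartheta},$$
*where $\vartheta$ is the polar angle, $z_k$ is the first positive zero of $J_{m_k}$, and $c_k>0$ normalizes. For all large $m$, these eigenfunctions persist with density $1-\epsilon'$.*

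For the second result, let $V_0,V_1,\dots$ be smooth real functions. Assume that $\sum_l\|V_l\|_{C^k}<\infty$ for all $k$, and that $V_1,V_2,\dots$ span a dense subspace of the continuous functions. Put
$$V=V_0+\sum_{l\ge1}g_lV_l,$$
with $g_l$ independent and uniform on $[-1,1]$.

**Theorem 2.** *Let $M$ be as in (B) or (L). Almost surely the spectrum of $H$ is simple and, for every $p$ and $\epsilon'>0$, every finite set of real orthonormal eigenfunctions persists with density $1-\epsilon'$.*

### 1.2 About the Theorems

In the ball, Theorem 2 includes the energy supercritical range $p(d-2)>2$. The potential may be arbitrarily small or arbitrarily large. The proofs apply unchanged to the focusing sign.

There are three main ingredients.

- Resonant eigenvalues form only short chains (Lemma 2.1). In the ball this comes from the recurrence for Bessel functions. On Liouville tori it holds across the separatrices.
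- Rational relations among the squared Bessel zeros are not known to be absent. Theorem 1 avoids this question: for the chosen modes, every resonant cluster is shorter than the shortest possible relation (Lemma 2.3).
- Approximate null vectors of the linearized operator either come from the phase symmetries or have a definite Krein signature (Lemma 4.3). This reduces the measure estimates to a dimension count.

We do not prove linear stability, and we do not treat non-integrable geometries. For $V=0$ and $d\ge3$ our result is only conditional on (Gi) and (Gii) of Section 2.2.

### 1.3 Earlier work

Quasi-periodic solutions of the NLS on $\mathbb T^d$ were constructed with external parameters in [B1, B2, EK], and without them in [W, PP]. Berti and Bolle treated multiplicative potentials on $\mathbb T^d$, for the forced NLS [BB1] and for the autonomous wave equation with generic potential [BB2]. Forced equations on homogeneous spaces and on flat tori are the subject of [BCP, BM].

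Beyond homogeneous spaces, [BFLM] proves long time existence on manifolds with globally integrable geodesic flow. The preprint [D] concerns response solutions of the Klein–Gordon equation on the disc. The preprint [LX] states a KAM theorem for parameter dependent equations under weak spectral asymptotics. The whispering gallery modes of Theorem 1 were used in [BGT] to prove instability. We know of no earlier parameter free construction with arbitrarily many non-radial frequencies for the NLS in a disc, and of no construction on general Liouville tori.

The Newton approach is due to Craig–Wayne [CW] and Bourgain. The shift $\theta$ below and the use of chains are Bourgain's. The polynomial scales follow [BB1]. The decomposition into resonant clusters and the amplitude–frequency map follow [W].

### 1.4 The linearized operator

We call the settings of the two Theorems Case 1 and Case 2. Adding an integer to $V$ only multiplies solutions by a phase, so we assume $H\ge1$. Rescale $u\to\delta u$ and put $\epsilon=\delta^{2p}$. Then $a\in(0,1]^b$, $u^{(0)}$ is identified with $\sum a_ke^{-i\varphi_k}\psi_k$, and we must solve
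$$F(u,\omega)_n:=(H-n\cdot\omega)u_n+\epsilon(|u|^{2p}u)_n=0,\qquad\langle u_{e_k},\psi_k\rangle=a_k .$$

We work in a *class* of sequences preserved by $F$. In Case 2, each $u_n$ is real. In Case 1, $u_n=0$ unless $\sum n_k=1$, and $u_n$ is $e^{i(n\cdot\mathbf m)\vartheta}$ times a real radial function, where $\mathbf m=(m_k)$.

For a function $h$ write $\mathbf h=(h,\bar h)$. The derivative of $(F,\bar F)$ in $u$ is $L(0)$, where
$$L(\theta)=H-y(n)\sigma+\epsilon W,\qquad y(n)=\theta+n\cdot\omega,$$
$$\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad W=\begin{pmatrix}(p+1)|u|^{2p}&p|u|^{2p-2}u^2\\ p|u|^{2p-2}\bar u^2&(p+1)|u|^{2p}\end{pmatrix}.$$
This is a self-adjoint operator on pairs $w=(w^+,w^-)$ in $L^2(\mathbb T^b\times M)$. Translation by $n$ changes $\theta$ into $\theta+n\cdot\omega$. A unit vector $w$ is *definite* if $|\langle\sigma w,w\rangle|\ge\frac12$.

The vectors $(\psi_k,0)$ and $(0,\bar\psi_k)$, placed at any $n$, are called *tangential*. Let $\mathbf e_k^\pm$ be these two vectors placed at $n=\pm e_k$ respectively, and let $\mathcal S$ be the set of these $2b$ vectors. The compression of $L(0)$ to $\mathcal S^\perp$ is denoted by $L^\perp$.

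In Case 1, $L$ preserves the two numbers $\sum n_k\mp1$ and $n\cdot\mathbf m-\ell$, where $\ell$ is the angular momentum of $w_n^\pm$. We call the resulting invariant subspaces *sectors*. In Case 2 the whole space is one sector.

Finally, with normalized measure on $\mathbb T^b$, put
$$\mathcal H(\xi)=\frac1{p+1}\int_{\mathbb T^b\times M}\Big|\sum_k\sqrt{\xi_k}e^{-i\varphi_k}\psi_k\Big|^{2p+2},\qquad\Omega(a)=\nabla\mathcal H(a_1^2,\dots,a_b^2).$$

*Notations.* The norm $\|\cdot\|$ is the $L^2$ or operator norm. On lattices, $|\cdot|$ is the sup norm, $\langle n\rangle=1+|n|$, and $B(x,N)$ is the cube of radius $N$. A set is *$B$-connected* if any two of its points are joined inside it by steps of length at most $B$. Such a set has $B$-connected subsets of every smaller size through any given point.

## 2. The separation and genericity conditions

### 2.1 Separation of the eigenvalues

A *mode* is an element of the separated eigenbasis of $-\Delta$. It has an eigenvalue $\lambda=z^2$ and an integer *label* $\ell=O(1+\lambda)$, defined as follows.

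In (B), $\ell$ is the angular momentum if $d=2$, and the degree of the zonal harmonic if $d\ge3$. In (L), the modes are products $\phi_1(x)\phi_2(y)$ with
$$-\phi_1''=z^2(f_1-E)\phi_1,\qquad-\phi_2''=\alpha^2z^2(f_2+E)\phi_2 .$$
They are the joint eigenfunctions of $-\Delta$ and the commuting operator $\mathcal B=\partial_x^2-f_1\Delta$, whose eigenvalue is $\lambda E$. We put $e=zE$ and $\ell=\lfloor e\rfloor$, with $e=0$ for the constant mode.

Let $P_\ell$ project onto the modes with label $\ell$. In (L), let $X^k=C^k$. In (B), let $X^k$ consist of the functions whose derivatives of order at most $k$ along rotation fields are continuous. These are algebras. By elliptic regularity, $(1-\Delta)^{-1}$ maps each space of a chain
$$L^2\supset L^{q_1}\supset\dots\supset X^0\supset X^1\supset\cdots\tag{2.1}$$
into the next, and $X^0$ is reached in at most $d$ steps.

**Lemma 2.1.** *(i) For every $s$ there is $k(s)$ such that $\|P_\ell fP_{\ell'}\|\le C\|f\|_{X^{k(s)}}\langle\ell-\ell'\rangle^{-s}$.*

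*(ii) There is $C_0$ such that, for $B\ge2$, a set of modes which is $B$-connected in the variables $(\ell,\lambda)$ has at most $B^{C_0}$ elements.*

In proving (ii) we may take $B$ to be a large integer.

*Proof for (B).* Only the spherical harmonics of $f$ of degree at least $|\ell-\ell'|$ contribute to $P_\ell fP_{\ell'}$. This gives (i).

For (ii), identify the labels $\pm\ell$ and put $\nu=|\ell|+d/2-1$. Then $J_\nu(z)=0$ and $z>\nu$, and distinct zeros of $J_\nu$ are more than $3$ apart. Write
$$\cos\gamma=\frac\nu z,\qquad\mathsf J=\begin{pmatrix}0&1\\-\sin^2\gamma&0\end{pmatrix}.$$
Recall that $J_{\nu+1}=\frac\nu zJ_\nu-J_\nu'$ and $J_{\nu+1}'=J_\nu-\frac{\nu+1}zJ_{\nu+1}$. Hence, within distance $B$ of $(\nu,z)$, raising the order multiplies $(J,J')$ by $\cos\gamma-\mathsf J+O(B/z)$. By Bessel's equation, differentiation in $z$ multiplies it by $\mathsf J+O(B/z)$. Moreover
$$(\cos\gamma-\mathsf J)^je^{\zeta\mathsf J}=\cos\phi-\frac{\sin\phi}{\sin\gamma}\mathsf J,\qquad\phi=j\gamma-\zeta\sin\gamma,$$
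which has norm $O(B)$ for $|j|,|\zeta|\le B$. So for $z\ge B^5$, variation of constants gives
$$J_\nu(z)=J_{\nu+j}(z+\zeta)=0\ \Longrightarrow\ |\sin(j\gamma-\zeta\sin\gamma)|\le CB^4z^{-1}\sin\gamma .\tag{2.2}$$
This also holds for negative integer orders.

Take a connected set of $B^{20}$ modes, one of which has $z\ge B^{21}$. On this set $z$ varies by at most $1$. Neighbours have $|\zeta|\le B/z$, and so $j\neq0$. By (2.2), every element satisfies
$$|\nu-z\cos(\pi q/j)|\le CB^4$$
for some integers $0\le q\le j\le B$. There are only $CB^6$ such modes, a contradiction. Thus a connected set with at least $B^{20}$ elements lies in $z<B^{21}$, and Weyl's bound concludes. $\square$

*Proof for (L).* The operator $\mathcal B(-\Delta)^{-1/2}$ is pseudodifferential of order one, with eigenvalues $e$. Its iterated commutators with $f$ are bounded by $C^k$ norms of $f$. This gives (i).

For (ii), put
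$$S_1(E)=\int(f_1-E)_+^{1/2},\qquad S_2(E)=\int(f_2+E)_+^{1/2},\qquad\Phi_1=zS_1,\quad\Phi_2=\alpha zS_2 .$$
Let $E_1=\min f_1>0$, $E_2=-\min f_2<0$ and $\mathsf d_j=|E-E_j|$. On the range $[-\max f_2,\max f_1]$ of $E$, the function $S_j$ is smooth except at $E_j$, and $|S_j'|\ge c$. Near $E_j$ we have $|S_j'|\asymp|\log\mathsf d_j|$ and $|S_j''|\asymp1/\mathsf d_j$.

*Quantization.* We have
$$\operatorname{dist}(\Phi_j,\tfrac\pi2\mathbb Z)\le\frac C{z\mathsf d_j},\qquad\#\{\text{zeros of }\phi_j\}=\frac{\Phi_j}\pi+O(1).\tag{2.3}$$
For $\mathsf d_j\ge c$ this is the Bohr–Sommerfeld rule, which is uniform down to the bottom of a non-degenerate well [HR].

For small $\mathsf d=\mathsf d_j$, write the equation as $-\phi''=z^2q\phi$, with the minimum of $q$ at $0$. The Liouville–Green error is $O\big(z^{-1}\int q^{-1/4}|(q^{-1/4})''|\big)$ [O, Ch. 6]. This is $O(1/z\mathsf d)$ on $|x|\ge C\sqrt{\mathsf d}$, and on the whole circle if $q>0$. If $q$ changes sign, rescale $x$ by $\sqrt{\mathsf d}$. We get a compact family of problems with simple turning points and large parameter $z\mathsf d$. The Airy connection formula then has error $O(1/z\mathsf d)$ [O, Ch. 11], and the barrier contributes $O(e^{-cz\mathsf d})$. Finally, if $z\mathsf d\le C$, only the count of zeros is at issue. It follows from Liouville–Green on $|x|\ge Cz^{-1/2}$ and Sturm comparison on the rest.

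By symmetry, we work from now on where $E\ge E_2/2$, so that $\mathsf d_2\asymp1$. Write $\mathsf d=\mathsf d_1$.

*A count.* Suppose that $\lambda$ and $e$ range over intervals of lengths $\Lambda_1,\Lambda_2\ge1$, with $z\ge(\Lambda_1\Lambda_2)^2$. Then there are at most $C\Lambda_2$ modes.

Indeed, (2.3) with $j=2$ confines $e$ to $C\Lambda_2$ intervals of length $C\Lambda_1/z$. On each of them $\Phi_1,\Phi_2$ vary by $O(1)$, and so do the Sturm–Liouville indices of $\phi_1,\phi_2$. A pair of indices determines the mode, because $\lambda E$ increases with $\lambda$ along the eigencurves of the first equation and decreases along those of the second.

*The choice of $\alpha$.* Put $R=S_1'/S_2'$. For almost every $\alpha$ there is $c>0$ such that
$$\mathsf d|R'(E)|+|R(E)-\alpha q_1/q_2|\ge c|q_2|^{-6}\tag{2.4}$$
for all integers $q_1$ and $q_2\ne0$. Near $E_1$ this is automatic. Elsewhere $R$ is $C^2$. Cutting into intervals of length $\sqrt t$ shows that the $t$-neighbourhood of $R(\{|R'|\le t\})$ has measure $O(\sqrt t)$. Borel–Cantelli then gives (2.4).

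*Conclusion.* Take a connected set of $B^{10}$ modes, one of which has $z\mathsf d\ge B^{40}$. On this set $R$ and $\mathsf dR'$ vary by $O(B^{-29})$. For two neighbours, (2.3) gives integers $q_1$ and $q_2=O(B)$ with
$$S_1'\,\Delta e=\tfrac\pi2q_1+O(B^2/z\mathsf d),\qquad\alpha S_2'\,\Delta e=\tfrac\pi2q_2+O(B^2/z).$$
If $q_2=0$, then $\Delta e=O(B^2/z)$. Otherwise $R=\alpha q_1/q_2+O(B^2/z\mathsf d)$. Only one fraction can occur on the set, and then $\mathsf d|R'|\ge cB^{-6}$ by (2.4). It follows that $e$ stays in an interval of length $CB^8$. This contradicts the count.

So a connected set with at least $B^{10}$ elements lies in $|e-zE_1|<B^{40}$. By the count again, if it has at least $B^{41}$ elements, it lies in $z<B^{165}$. Weyl's bound concludes. $\square$

### 2.2 Generic potentials

Let $\mu_j$ be the eigenvalues of $H$, and put $\tau_0=b+d+1$. Case 2 uses only the following two conditions.

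**(Gi)** For some $c>0$ and all $n\in\mathbb Z^b$ and $j,j'$,
$$|n\cdot\omega^{(0)}-\mu_j-\mu_{j'}|\ge c\langle n\rangle^{-\tau_0},$$
except when $n=e_k+e_{k'}$ and $j,j'$ are the indices of $\psi_k,\psi_{k'}$.

**(Gii)** $\det\nabla^2\mathcal H\not\equiv0$.

Taking one or both indices tangential in (Gi) gives the same type of bound for $|n\cdot\omega^{(0)}-\mu_j|$ and $|n\cdot\omega^{(0)}|$, apart from their trivial zeros.

**Lemma 2.2.** *Almost surely the spectrum is simple, and (Gi), (Gii) hold for every finite set of eigenfunctions. The same is true after adding any integer to $V$.*

*Proof.* We use analytic continuation in $V$, as in [T, PS]. Fix $J$. Let $\mathcal U$ be the set of real $V\in X^0$ for which $\mu_1,\dots,\mu_J$ are simple.

Let $\psi,\psi'$ be orthonormal real eigenfunctions with the same eigenvalue. Every non-trivial combination of $\psi^2-\psi'^2$ and $\psi\psi'$ is a product of two eigenfunctions, so it is non-zero by unique continuation. By compactness, any segment of potentials lies in a finite dimensional affine space on which these two functions define independent functionals, for all such pairs among the first $J$ eigenvalues and all potentials near the segment.

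In this affine space the complement of $\mathcal U$ is semi-analytic. It contains no hypersurface near the segment. Otherwise the multiplicity would be constant on a piece of the hypersurface, and first order perturbation theory would make both functionals vanish on its tangent space. So $\mathcal U$ is dense and connected.

The zero set of a non-zero analytic function of $V$ has probability $0$. Indeed, it is covered by countably many sets on which some derivative in the $g_l$ vanishes and a next derivative does not, and Fubini's theorem applies to each. Applied to local discriminants, this gives $V\in\mathcal U$ almost surely.

Now take $J$ disjoint closed shells in (B), or discs in (L). Consider $V_*+tV_{**}$, where $V_{**}\ge0$ vanishes exactly on these wells. Choose $V_*$ constant on each well, so that their Dirichlet ground energies are distinct and lie below all their excited energies. As $t\to\infty$, the first $J$ eigenfunctions converge in $L^2$ to functions with disjoint supports. They stay bounded, by heat kernel domination. So for large $t$ their squares are linearly independent, and $\mathcal H$ is close to $\sum c_k\xi_k^{p+1}$ with $c_k>0$. By analyticity, independence of the squares and (Gii) hold almost surely.

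Since the gradient of an eigenvalue is the square of its eigenfunction, each single expression in (Gi) is almost surely non-zero.

For large $n$, cover the potentials with independent $\psi_1^2,\dots,\psi_b^2$ by countably many small balls. On each ball and for each $n$, one of $b$ fixed variables $g_l$ satisfies $|\partial_{g_l}(n\cdot\omega^{(0)})|\ge c|n|$. The $\mu_j$ are uniformly Lipschitz in $g_l$. So each inequality in (Gi) fails with probability $O(|n|^{-\tau_0})$. Only $O(|n|^d)$ pairs $j,j'$ matter, and Borel–Cantelli concludes. $\square$

### 2.3 The disc without potential

Let $\Lambda(\ell)$ be the lowest eigenvalue with label $\ell$, and put $\varpi=\Lambda(m+1)-\Lambda(m)\sim2m$. The energy of a mode in the rotating frame is
$$\mathcal E=\lambda-\Lambda(m)-\varpi(\ell-m).$$
Write $W^{(0)}(a)$ for $W$ at $u=u^{(0)}$. In this subsection constants do not depend on $m$.

**Lemma 2.3.** *Fix $R$, $K$ and $\epsilon'$, and let $m$ be large.*

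*(i) $\mathcal E\ge0$, and $\mathcal E\le C$ on the $\psi_k$. A set of modes which is $R$-connected in $(\ell,\mathcal E)$ has $o(m)$ elements. It has at most $C(R)$ elements if $\mathcal E\le m^{5/4}$ on it.*

*(ii) If $q\in\mathbb Z^b$, $\sum q_k=q\cdot\mathbf m=0$ and $0<|q|\le cm$, then $q\cdot\omega^{(0)}\ne0$.*

*(iii) If $|q|\le K$, $\sum q_k=2$, $q\cdot\mathbf m=\ell+\ell'$ and $q\cdot\omega^{(0)}=\lambda+\lambda'$ for two modes, then these modes are some $\psi_k,\psi_{k'}$, and $q=e_k+e_{k'}$.*

*(iv) Finitely many closed cubes in $(0,1]^b$, independent of $m$, cover measure at least $1-\epsilon'/2$. On each of them $\Omega$ is bi-Lipschitz and*
$$\|W^{(0)}(a)-W^{(0)}(a')\|\le C|\Omega(a)-\Omega(a')| .\tag{2.5}$$

*Proof.* For fixed $k$, the square of the $k$th zero of $J_\ell$ has a complete expansion
$$\ell^2+\beta_k\ell^{4/3}+\beta_k'\ell^{2/3}+\cdots\qquad(\ell\to\infty),$$
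with $0<\beta_1<\beta_2$ [DLMF, §10.21]. So the second differences of $\Lambda$ tend to $2$. Also $\mathcal E\ge cm^2$ when $\ell\le m/2$, and $\mathcal E\ge cm^{4/3}$ when $\lambda\ne\Lambda(\ell)$. This proves (i), except for the bound $o(m)$.

For that bound, fix a small $\varkappa>0$ and take a connected set with at most $m$ elements. We show that it has at most $C\varkappa m+C(\varkappa)$ elements. On this set $z^2=Z^2+O(m)$, where $Z^2=\varpi\ell+\text{const}$. Put
$$\cos\gamma=\ell/z,\qquad t=\varpi/2z,\qquad\Psi=\gamma-t\sin\gamma .$$
Along the curve $z=Z$, a computation gives
$$\frac{d\Psi}{d\ell}=-\frac{(1-t\cos\gamma)^2-t^2\sin^2\gamma}{z\sin\gamma}=-\frac{Q(\ell)}{z^5\sin\gamma},\tag{2.6}$$
where $Q$ is a quadratic polynomial with leading coefficient $\varpi^2/2$.

We discard three groups, each of $O(\varkappa m)$ modes.

- The modes with $z\le\varkappa m$. Here each unit interval of $z$ allows $O(1)$ values of $\ell$.
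- The modes with $\varkappa m<z\le5m$ and $\sin\gamma\le\varkappa^2$. Since $Z^2-\ell^2$ is quadratic, they have $O(\varkappa^2m)$ labels, and each label carries $O(1/\varkappa)$ modes.
- The other modes whose label is within $\varkappa^2m$ of a root of $Q$.

Constants may now depend on $\varkappa$. Each remaining mode has a neighbour with $\Delta\ell=j$, $0<|j|\le R$, and $\Delta z=jt+O(1/z)$. By (2.2),
$$|\sin j\Psi|\le Cz^{-1}\sin\gamma .$$
If $z>5m$, then $t\le\frac14$, and this inequality forces $\sin\gamma\ge c$. So $\sin\gamma\ge c$ on all remaining modes, and replacing $z$ by $Z$ changes $\Psi$ by $O(1/z)$.

By (2.6), the remaining labels lie in $O(1)$ intervals on which $|d\Psi/d\ell|\ge c/z$. On these intervals $\Psi$ is bounded and $z$ varies by a bounded factor. Hence there are $O(1)$ remaining labels, which proves (i).

For (ii), let $r\ge2$ be the first index with $\sum q_kj_k^r\ne0$. Then $r<b$, by Vandermonde's determinant. Apply Taylor's formula at $m$ to a long truncation of the expansion of $\Lambda$. The term of order $r$ has size at least $cm^{4/3-r}$, and the remainder is $O(|q|m^{1/3-r})$. This proves (ii).

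In (iii), both modes have $\mathcal E\le CK$. So they are lowest modes, with labels $m+O_K(1)$. The argument for (ii) shows that the measure $\sum q_k\delta_{m_k}-\delta_\ell-\delta_{\ell'}$ vanishes.

For (iv), the Airy asymptotics [DLMF, §10.20] give $|\psi_k|\le Cm^{1/3}$. They also show that the profiles $m^{-1/3}|\psi_k|$, in the variable $m^{2/3}(1-|x|)$, have a common non-zero limit in $L^2$. So $\partial_aW^{(0)}=O(m^{2p/3})$, and $m^{-2p/3}\mathcal H$ tends to a positive multiple of
$$\frac1{p+1}\sum_{|\beta|_1=p+1}\binom{p+1}{\beta}^2\xi^\beta .$$
At $\xi=e_1$ the Hessian of this polynomial has first diagonal entry $p$. The Schur complement of that entry is $-p(p+1)(\mathbf 1\mathbf 1^T+\frac p2I)$. So the Hessian determinant is not identically zero, and we take small cubes away from its zeros. $\square$

## 3. The first scale

Fix a closed cube $\mathcal Q\subset(0,1]^b$ on which $\Omega$ is bi-Lipschitz. In Case 1, take one of the cubes of Lemma 2.3. Constants may now depend on $\mathcal Q$, $V$ and the $\psi_k$.

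Choose a power $\chi$ of $3/2$ with $\chi\ge4C_0+4b+100$. Then choose $\tau$ large, then $s$ large, and finally $\epsilon$ small. For $i\ge-2$, put
$$N_i=\epsilon^{-\chi^i/4\tau},\qquad\eta_i=\epsilon N_i^{-\tau},\qquad\rho_i=\epsilon N_i^{-\tau/3}.$$
Thus $\eta_0=\epsilon^{5/4}$. We use the norms
$$\|u\|_*=\sum_n\langle n\rangle^s\|u_n\|_{X^{k(s)}},\qquad|u|_t=\sum_n\langle n\rangle^t\|u_n\|_{L^\infty}.$$

By (Gi) or Lemma 2.3(iii), the equation can be solved to first order. This gives
$$u^{(1)}=u^{(0)}+\epsilon v_1(a),\qquad\omega^{(1)}=\omega^{(0)}+\epsilon\Omega(a),$$
where $v_1$ is smooth in $a$ and has finite support. The error $F(u^{(1)},\omega^{(1)})$ and its derivatives in $a$ are $O(\epsilon^2)$.

An *approximation* is a pair $(u,\omega)$, with $u$ in the class and of finite support, such that $\langle u_{e_k},\psi_k\rangle=a_k$ and
$$\epsilon\|u-u^{(1)}\|_*+|\omega-\omega^{(1)}|\le\epsilon^{7/4}.\tag{3.1}$$

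A *site* is a point $x=(n,\ell)\in\mathbb Z^{b+1}$. We write $w_x=P_\ell w_n$ and $\|w\|_\infty=\sup_x\|w_x\|$. For every approximation, Lemma 2.1(i) gives
$$L=D+T,\qquad D=-\Delta-y(n)\sigma,\qquad\|T(x,x')\|\le C\langle x-x'\rangle^{-s}.$$
Fix a constant $C_T\ge1+2\sup_x\sum_{x'}\|T(x,x')\|$. Local estimates are meant for all bounded $w$ such that $Lw$ is defined at the sites involved.

**Proposition 3.1.** *There is $\mathcal G_{-1}\subset\mathcal Q$, whose complement has measure $o(1)$ as $\epsilon\to0$, such that the following holds for $a\in\mathcal G_{-1}$, every approximation and every $\theta$.*

*(i) If $\|Lv\|\ge\eta_0\|v\|$ for all $v$ supported in $B(x,N_0)$, then for all $w$, with $i=0$,*
$$\|w_x\|\le N_i^{10\tau}\max_{B(x,N_i)}\|(Lw)_{x'}\|+N_i^{-b-2}\|w\|_\infty .\tag{3.2}$$

*(ii) Let $w$ be a unit vector in one sector, with $\|Lw\|\le2\eta_0$ and all tangential coefficients at most $\epsilon^{1/20}$. Then one of $w^\pm$ has norm $o(1)$ on $|n|\le N_1$.*

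*(iii) If $w\perp\mathcal S$ lies in the sector of $\mathcal S$ and $|n|\le N_1$, then*
$$\|w_n\|\le C\epsilon^{-1.1}\max_{|n'-n|\le C}\|(L^\perp w)_{n'}\|+\epsilon^{1/4}\sum_{n'}\langle n-n'\rangle^{-s}\|w_{n'}\| .\tag{3.3}$$
*If $u$ is supported in $|n|\le K$, the sum runs over $|n-n'|\le C+2pK$.*

### 3.1 Three lemmas used at every scale

Let $N=N_i$ for some $i\ge-2$, and put $N'=N^\chi$.

**Lemma 3.2.** *Let $\Sigma$ be a set of sites whose $10N^2$-connected subsets have at most $N^{\chi-3}$ elements. Suppose that, for some $\Gamma\ge1$, all $x\notin\Sigma$ and all $w$,*
$$\|w_x\|\le\Gamma\max_{B(x,N)}\|(Lw)_{x'}\|+\tfrac12\|w\|_\infty .\tag{3.4}$$
*If $\|Lv\|\ge\eta\|v\|$ for all $v$ supported in $B(x_0,N')$, then*
$$\|w_{x_0}\|\le N'^{\,b+2}\Gamma\eta^{-1}Y,\qquad Y:=\max_{B(x_0,N')}\|(Lw)_x\|+N^{-s/2}\|w\|_\infty .$$

*Proof.* Apply (3.4) to $1_{B(x,2N)}w$. For $x\in B(x_0,N'/2)\setminus\Sigma$ this gives
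$$\|w_x\|\le\Gamma Y+\tfrac12\max_{B(x,2N)}\|w_{x'}\| .$$
Iterating $N$ times, we get $\|w_x\|\le3\Gamma Y$ at the sites of $B(x_0,N'/3)$ whose distance from $\Sigma$ exceeds $2N^2$.

Let $U$ be the $5N^2$-neighbourhood of the $10N^2$-connected component of $x_0$ in $\Sigma\cup\{x_0\}$. Then $U\subset B(x_0,N'/4)$, and the last bound holds within distance $N$ of the boundary of $U$. Write
$$L1_Uw=1_ULw+[T,1_U]w.$$
The entries of the commutator with $|x-x'|\le N$ involve only this boundary layer. The others contribute at most $|U|Y$. So $\eta\|1_Uw\|\le C|U|\Gamma Y$. $\square$

We shall use the following fact from linear algebra.

$(\ast)$ Let $\sigma$ be a self-adjoint contraction and $0<t\le1/(100q)$. Suppose that unit vectors $w_j$ lie within $t$ of a space of dimension $q$. Suppose also that $|\langle\sigma w_j,w_j\rangle|\ge\frac14$, and $|\langle\sigma w_j,w_k\rangle|\le t$ for $j\ne k$. Then there are at most $q$ vectors.

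Indeed, the projections of $q+1$ of them onto that space would have a diagonally dominant $\sigma$-Gram matrix.

**Lemma 3.3.** *Fix a cube $B(x,N)$.*

*(i) For each $L$ there is a space of dimension at most $N^{b+2}$ such that every $w$ supported in the cube lies within $\|Lw\|$ of it.*

*(ii) Let $\rho\le1$ and $\eta\le\rho N^{-2b-6}$. Consider the $\theta$ in a unit interval for which the cube supports a definite $w$ with $\|L(\theta)w\|\le2\eta$. They are covered by $CN^{3b+8}$ intervals of length $2\rho$.*

*Proof.* By Lemma 2.1(ii), each site carries $O(1)$ basis vectors on which $|D|\le C_T$. On the span of the other basis vectors in the cube, the compression of $L$ has an inverse of norm at most $1$. Solving for these other components proves (i).

For (ii), take $\rho$-separated values $\theta_j$ in an interval of length $N^{-2b-6}$. By self-adjointness, $|\theta_j-\theta_k|\,|\langle\sigma w_j,w_k\rangle|\le4\eta$. By (i) and $(\ast)$, there are at most $N^{b+2}$ such values. $\square$

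**Lemma 3.4.** *Let sets $\Theta(\ell)\subset\mathbb R$ and a number $\rho$ satisfy the following.*

- *For each $y\in\Theta(\ell)$ there is a mode $(\ell',\lambda)$ with $|\ell'-\ell|+\big|\lambda-|y|\big|\le CN$.*
- *In each unit interval, $\Theta(\ell)$ is covered by $N^{3b+9}$ intervals of length $2\rho$.*
- *$|n\cdot\omega|>2\rho$ for $0<|n|\le N'$.*

*Then every $10N^2$-connected subset of $\{(n,\ell):y(n)\in\Theta(\ell)\}$ has at most $N^{\chi-3}$ elements.*

*Proof.* Take a connected set with $\lfloor N^{\chi-3}\rfloor$ elements. The associated modes are $CN^2$-connected. By Lemma 2.1(ii), both $\ell$ and $|y|$ range over intervals of length $N^{2C_0+3}$. By the choice of $\chi$, two sites have the same label and their values of $y$ lie in the same covering interval. This contradicts the third assumption. $\square$

In our applications the first assumption holds automatically. Without such a mode, $|D|\ge C_T$ on the whole cube, and the cube supports no approximate null vector.

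### 3.2 Proof of Proposition 3.1 in Case 2

Here $\mathcal G_{-1}=\mathcal Q$.

(i) First apply Lemma 3.2 to $H-y(n)\sigma$ on the line $\{n\}\times\mathbb Z$, with $N=N_{-2}$, $\Gamma=1$ and $\eta=\epsilon^{1/2}$. Take for $\Sigma$ the sites that carry a basis vector with $|D|\le C_T$. Lemma 2.1(ii) bounds its connected subsets.

Let $\Theta(\ell)$ be the set of $y$ such that $\|(H-y\sigma)v\|<\epsilon^{1/2}$ for some unit vector $v$ with labels within $N_{-1}$ of $\ell$. Since $\epsilon W=O(\epsilon)$, we obtain (3.4) for $L$, with $N=N_{-1}$ and $\Gamma=\epsilon^{-1}$, whenever $y(n)\notin\Theta(\ell)$.

The vector $v$ can be chosen with only one non-zero component, and it is then definite. So Lemma 3.3, for the operator without $\epsilon W$, gives the covering in Lemma 3.4 with $\rho=\epsilon^{1/4}$. Condition (Gi) gives the third assumption of that lemma. A second use of Lemma 3.2 yields (3.2).

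(ii) Expand $w$ in the eigenbasis of $H$. The components with $|\mu_j\mp y(n)|>\epsilon^{1/2}$ have total norm $O(\epsilon^{1/2})$. The tangential components in $|n|\le N_1$ have total norm $o(1)$. By (Gi), the remaining components in $|n|\le N_1$ all belong to $w^+$, or all to $w^-$.

(iii) By (Gi), the inverse of $H-(n\cdot\omega)\sigma$ on $\mathcal S^\perp$ has norm at most $CN_1^{\tau_0}$ for $|n|\le N_1$. $\square$

### 3.3 Proof of Proposition 3.1 in Case 1

Use the basis $(\phi,0)$, $(0,\bar\phi)$ at each $n$, where $\phi$ runs over the modes. These vectors have *sign* $+$ and $-$ respectively. Call a basis vector *resonant* if $|D|\le\epsilon^{1/2}$ on it, and let $\Pi$ project onto the resonant vectors. Join two resonant vectors if they lie in the same sector and $|n-n'|\le2p$. The connected components are the *clusters*. The operator $W^{(0)}$ does not connect different clusters.

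*Structure of the clusters.* Let $\epsilon$ be small. By Lemma 2.3(iii), a cluster that contains a tangential vector, or both signs, lies in a translate of $\mathcal S$. Call the other clusters *signed*.

The modes of a signed cluster are $R$-connected in $(\ell,\mathcal E)$, with $R$ independent of $m$. By Lemma 2.3(ii), a connected subset of at most $cm/2p$ vectors repeats no mode. By Lemma 2.3(i), the cluster therefore has $o(m)$ elements. It has $O(1)$ elements if $\mathcal E\le m^{5/4}$ on it.

Now take resonant vectors of opposite signs in one sector, with $|n|,|n'|\le2N_1$. Then $q=n-n'$ satisfies
$$\textstyle\sum q_k=2,\qquad q\cdot\mathbf m=\ell+\ell',\qquad q\cdot\omega^{(0)}=\lambda+\lambda'+o(1).$$
Hence $\mathcal E+\mathcal E'\le C|q|$, with $C$ independent of $m$.

Suppose that one of the two clusters is signed, and let $\varrho$ be the larger of their diameters in $n$. If $\mathcal E\le m^{5/4}$ on both, then $\varrho=O(1)$ and Lemma 2.3(iii) applies. Otherwise $\varrho=o(m)$ and $|q|\ge cm^{5/4}$. In both cases, for any fixed $K$ and large $m$,
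$$|n-n'|\ge K(1+\varrho).\tag{3.5}$$

*Excision.* Let $L_{\mathcal C}$ be the compression of $D+\epsilon W^{(0)}$ to a cluster $\mathcal C$. For a signed cluster, $\sigma L_{\mathcal C}$ is a Hermitian matrix minus $\theta$. Call the eigenvalues of this matrix, computed with $\omega=\omega^{(1)}$, the *roots* of $\mathcal C$.

Regard the roots as functions of $\Omega$. By (2.5), each root equals $-\epsilon\,n\cdot\Omega$ plus a function with Lipschitz constant $C\epsilon(1+\varrho)$. Here $n$ is any point of $\mathcal C$, and $C$ is independent of $m$. Choose $K$ large. For two signed clusters as in (3.5), a difference of roots is then monotone in the direction $n-n'$, with slope at least $\epsilon$. The same holds for the roots themselves when (3.5) holds with $\mathcal S$ as the second cluster.

Only $N_1^C$ sets can occur as such clusters in $|n|\le2N_1$, since their modes have $\lambda\le CN_1$. Remove the amplitudes for which one of these differences or roots has modulus at most $\epsilon^{1.1}$. Also remove those with $|n\cdot\omega^{(1)}|\le\epsilon^{1.05}$ for some $0<|n|\le2N_1$. The measure removed is at most $N_1^C\epsilon^{1/20}=o(1)$. This defines $\mathcal G_{-1}$. Passing from $\omega^{(1)}$ to $\omega$ changes these quantities by only $O(N_1\epsilon^{7/4})$.

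*Estimates.* Put $f=Lw$ and $w_x^\sharp=\sum_{x'}\langle x-x'\rangle^{-s}\|w_{x'}\|$. Then
$$\|(1-\Pi)w_x\|\le\epsilon^{-1/2}\|f_x\|+C\epsilon^{1/2}w_x^\sharp .\tag{3.6}$$
Since $W-W^{(0)}=O(\epsilon^{3/4})$, the part $w_{\mathcal C}$ of $w$ on a cluster that meets $x$ satisfies
$$\|L_{\mathcal C}w_{\mathcal C}\|\le C\max_{B(x,C)}\|f_{x'}\|+C\epsilon^{3/2}w_x^\sharp .\tag{3.7}$$

(i) The vector $v=w_{\mathcal C}-\epsilon D^{-1}(1-\Pi)W^{(0)}w_{\mathcal C}$ is supported in $B(x,C)$ and satisfies
$$Lv=L_{\mathcal C}w_{\mathcal C}+O(\epsilon^{3/2}\|w_{\mathcal C}\|).$$
So the hypothesis gives $\eta_0\|w_{\mathcal C}\|\le2\|L_{\mathcal C}w_{\mathcal C}\|$. Now (3.6) and (3.7) imply (3.2).

(ii) By (3.7), $\|w_{\mathcal C}\|\le C\epsilon^{0.15}$ for a signed cluster, unless $\theta$ is within $\epsilon^{1.1}/3$ of one of its roots. By the excision, all such exceptional clusters have the same sign. In one sector, only $O(N_1^b)$ clusters meet $|n|\le N_1$. Together with (3.6), this proves (ii).

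(iii) Here $\theta=0$, and $\mathcal S$ is a cluster. For signed clusters, the excision gives $\|L_{\mathcal C}^{-1}\|\le C\epsilon^{-1.1}$.

Consider a cluster in $\mathcal S+n$, $n\ne0$, and put $\theta'=n\cdot\omega$. If $|\theta'|\ge C\epsilon$, the diagonal dominates. Otherwise the cluster is the whole translate, and $L_{\mathcal C}=\epsilon\mathcal W-\theta'\sigma+O(\epsilon^{7/4})$, where $\mathcal W$ is bounded and Hermitian. By phase invariance, $\mathcal W$ kills the vectors $\mathbf e_k^+-\mathbf e_k^-$. These span a maximal $\sigma$-isotropic space, so $(\sigma\mathcal W)^2=0$. Thus again
$$\|L_{\mathcal C}^{-1}\|\le C\epsilon/\theta'^2\le C\epsilon^{-1.1}.$$
Now (3.6) and (3.7) give (3.3). $\square$

## 4. The higher scales

### 4.1 The induction

Let $K_r=K_1^{(3/2)^{r-1}}$, with $K_1=\epsilon^{-\kappa}$. We take $\kappa$ small in terms of $s$, and such that $N_i=K_{r_i}$ for integers $r_i$, $i\ge0$. Put $d_r=\epsilon^{(7/4)^{r-1}/20}$. For $a\in\mathcal G_{i-1}$ we shall construct approximations $(u^{(r)},\omega^{(r)})$, $r\le r_i$, with the following properties.

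**(Hi)** $u^{(r)}$ is supported in $|n|\le K_r$, and $\|F(u^{(r)},\omega^{(r)})\|_*\le\epsilon^{1.9}d_r$.

**(Hii)** $\epsilon\|u^{(r+1)}-u^{(r)}\|_*+|\omega^{(r+1)}-\omega^{(r)}|\le\epsilon^{1.8}d_r^{1/2}$.

Since $\kappa$ is small, $d_r^{1/2}\le K_r^{-3s}$.

Using the approximation with index $r_i$, define
$$\Theta_i(\ell)=\{\theta:\ \|L(\theta)w\|<2\eta_i\text{ for some unit }w\text{ supported in }B((0,\ell),N_i)\}.$$
Let $\mathcal G_i$ be the set of $a\in\mathcal G_{i-1}$ for which $\omega=\omega^{(r_i)}$ satisfies
$$\operatorname{dist}(n\cdot\omega,\mathbb Z)>3\rho_i\qquad\text{for }0<|n|\le N_{i+1},\tag{4.1}$$
$$|n\cdot\omega-\theta+\theta'|>\rho_i\qquad\text{for }N_{i+1}^{1/2}\le|n|\le N_{i+2}^{1/2}.\tag{4.2}$$
In (4.2), $\theta$ and $\theta'$ run over the points of $\{0\}\cup\bigcup_\ell\Theta_i(\ell)$ of modulus at most $2N_{i+2}$.

Given $\theta$ and an approximation with $r\ge r_i$, call a site $(n,\ell)$ *$i$-regular* if $y(n)\notin\Theta_i(\ell)$. By translation and (Hii), $\|Lv\|\ge\eta_i\|v\|$ for all $v$ supported within $N_i$ of such a site.

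**Lemma 4.1.** *If $a\in\mathcal G_{i-1}$ and $r\ge r_i$, then (3.2) holds at every $i$-regular site.*

For $i=0$ this is Proposition 3.1(i). In Sections 4.2 and 4.3 we fix $i$ and $a\in\mathcal G_{i-1}$, and assume the lemma at the levels up to $i$.

### 4.2 Solving the linearized equation

Suppose that all the sites above $n$ are $j$-regular, with $j<i$. Apply (3.2) to $1_{B(x,2N_j)}w$ and take the $\ell^2$ norm over the labels. This gives
$$\|w_n\|\le N_j^{11\tau}\max_{|n'-n|\le N_j}\|(Lw)_{n'}\|+CN_j^{-b-1}\sum_{n'}\Big\langle\frac{n-n'}{N_j}\Big\rangle^{-s/2}\|w_{n'}\| .\tag{4.3}$$
The sum runs over $|n-n'|\le2N_j+2pK_r$.

We use (4.3) for $|n|\ge N_{j+1}^{1/2}$. Then $N_j^{11\tau}\le|n|^{\tau/4}$, and
$$\langle n\rangle\le C\langle n'\rangle\langle(n-n')/N_j\rangle^2 .$$
So for $0\le t\le s/8$, the last term of (4.3), multiplied by $\langle n\rangle^t$, is at most $o(1)\sup_{n'}\langle n'\rangle^t\|w_{n'}\|$.

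Let $F'(h,\dot\omega)$ be the derivative of $F$ in both variables. Put $\mathbf t_k=i\partial_{\varphi_k}\mathbf u$. The doubled form of $F'(h,\dot\omega)$ is $L(0)\mathbf h-\sum_k\dot\omega_k\sigma\mathbf t_k$, and
$$\mathbf t_k=a_k(\mathbf e_k^+-\mathbf e_k^-)+O(\epsilon^{3/4}).\tag{4.4}$$
Put $\tau_1=\tau+b+d+2$.

**Lemma 4.2.** *Let $r_{i-1}\le r\le r_i$, where $r_{-1}=1$. Consider $h$ in the class, supported in $|n|\le K_{r+1}$, with $\mathbf h\perp\mathcal S$.*

*(i) For all such $h$ and all $\dot\omega$, $\ \epsilon|h|_0+|\dot\omega|\le C\epsilon^{-0.1}|F'(h,\dot\omega)|_{\tau_1}$.*

*(ii) Let $f$ be in the class and supported in $|n|\le(2p+1)K_r$. Then there are such $h$ and $\dot\omega$ with*
$$\|F'(h,\dot\omega)-f\|_*\le e^{-K_r^{1/3}}\|f\|_*,\qquad\epsilon\|h\|_*+|\dot\omega|\le\epsilon^{-0.1}K_{r+1}^{C(s)}\|f\|_* .$$

*Proof.* Put $K=K_{r+1}$. By (4.2) with $\theta'=0$, the estimate (4.3) holds at $\theta=0$ for $N_{j+1}^{1/2}\le|n|\le N_{j+2}^{1/2}$ and $j<i$. Together with (3.3), this covers $|n|\le4K$. So for $w\perp\mathcal S$, in the sector of $\mathcal S$ and supported in $|n|\le4K$,
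$$\sup_n\langle n\rangle^t\|w_n\|\le C\epsilon^{-1.1}\sup_n\langle n\rangle^{t+\tau}\|(L^\perp w)_n\|,\qquad0\le t\le s/8.\tag{4.5}$$

The identity
$$w=(1-\Delta)^{-1}\big[Lw+(1-V+y\sigma-\epsilon W)w\big]$$
moves us one step along (2.1), at the cost of one power of $\langle n\rangle$. The $\mathcal S$-components of $Lw$ are smooth and of size $O(\epsilon\|w\|)$. Hence
$$|h|_0\le C\epsilon^{-1.1}|L^\perp\mathbf h|_{\tau_1},\qquad\|h\|_*\le\epsilon^{-1.1}K^{C(s)}\|L^\perp\mathbf h\|_* .\tag{4.6}$$
By (4.4), the $\mathcal S$-components of $F'$ give $|\dot\omega|\le C(|F'(h,\dot\omega)|_0+\epsilon|h|_0)$. Also $\dot\omega$ contributes only $O(\epsilon^{3/4}|\dot\omega|)$ to the other components. With (4.6), this proves (i).

For (ii), let $\mathcal T$ be the restriction of $L^\perp$ to the vectors in (4.5). It is bounded below. Let $\mathbf f^\perp$ be the projection of $\mathbf f$ onto $\mathcal S^\perp$, and put $w=\mathcal T(\mathcal T^*\mathcal T)^{-1}\mathbf f^\perp$. Then $w$ has the symmetries of the class, $L^\perp w=\mathbf f^\perp$ on $|n|\le4K$, and $\|w\|\le\epsilon^{-1.1}K^C\|f\|$.

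For $CK_r\le|n|\le3K$, the estimates (3.3) and (4.3) give
$$\|w_n\|\le\tfrac12\max_{|n'-n|\le CK_r}\|w_{n'}\| .$$
So $\|w_n\|\le2^{-cK_r^{1/2}}\|w\|$ for $K/2\le|n|\le2K$. Near $|n|=K$, the identity above gives the same bound in $X^{k(s)}$, up to a power of $K$. Thus $\mathbf h=1_{|n|\le K}w$ solves $L^\perp\mathbf h=\mathbf f^\perp$ with the required accuracy, and (4.6) applies to it.

Apply this linear construction to $\mathbf f+\sum\dot\omega_k\sigma\mathbf t_k$. The $\mathcal S$-components give $b$ real equations for $\dot\omega$. By (4.4) and (4.6), their matrix is $\operatorname{diag}(a_k)+o(1)$. Solving them proves (ii). $\square$

### 4.3 The $\theta$ estimates

In this subsection we use the approximation with index $r_i$. Call $\theta$ *neutral* if $|\theta+n\cdot\omega|\le\rho_i$ for some $|n|\le N_i+1$.

**Lemma 4.3.** *If $\theta\in\Theta_i(\ell)$ is not neutral, then the vector $w$ in the definition of $\Theta_i(\ell)$ can be chosen definite.*

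*Proof.* The sector projections commute with $L$ and preserve supports. So we may take $w$ in one sector.

(a) *The tangential coefficients are small.* By (Hi), $\|L(0)\mathbf t_k\|\le N_i^{-s}$. By (3.1), $F'$ applied to $\partial_{a_k}(u^{(1)},\omega^{(1)})$ is $O(\epsilon^{7/4})$. Correcting this pair by Lemma 4.2 gives vectors $\mathbf g_k$ with
$$\mathbf g_k=\mathbf e_k^++\mathbf e_k^-+O(\epsilon^{1/2}),\qquad L(0)\mathbf g_k=\sum_lc_{kl}\,\sigma\mathbf t_l+O(N_i^{-s}),\qquad c_{kl}=O(\epsilon).$$
Pair $L(\theta)w$ first with $\mathbf t_k$ and then with $\mathbf g_k$. Since $|\theta|>\rho_i$, we get
$$|\langle\sigma w,\mathbf t_k\rangle|\le CN_i^{-2\tau/3},\qquad|\langle\sigma w,\mathbf g_k\rangle|\le CN_i^{-\tau/3}\le C\epsilon^{1/12}.$$
So the coefficients of $w$ on $\mathcal S$ are at most $\epsilon^{1/20}$. The same holds on every translate of $\mathcal S$ that meets the cube.

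(b) *$w$ is concentrated.* Let $\|w_x\|$ be largest at $x_*=(n_*,\ell_*)$, and put $y_*=y(n_*)$. Then $\|w_{x_*}\|\ge N_i^{-b-1}$. By (3.2), $x_*$ is not $j$-regular for any $j<i$. That is, $y_*\in\Theta_j(\ell_*)$ for all $j<i$.

Let $j_0\ge0$ be the least index with $|y_*|\le N_{j_0+2}$, and put $R=N_{j_0+1}^{3/4}$. We claim that $w$ has norm $o(1)$ on $|n-n_*|>R$. If $j_0\ge i$, then $w$ vanishes there.

Otherwise, let $j_0\le j<i$. By (4.2) with $\theta'=y_*$, all sites with $N_{j+1}^{1/2}\le|n-n_*|\le N_{j+2}^{1/2}$ are $j$-regular. These annuli reach beyond the support of $w$. Apply (4.3), centred at $n_*$, with $t=2b$. We get
$$\|w_n\|\le CN_{j_0+1}^{b}\langle n-n_*\rangle^{-2b},$$
which proves the claim.

(c) *The sign.* If $j_0=0$, apply Proposition 3.1(ii) after translating by $n_*$.

If $j_0>0$, then $|y_*|>N_{j_0+1}$. So $y(n)$ has constant sign on $|n-n_*|\le R$. Since $H\ge1$ and $\|(H-y\sigma)w\|\le C\epsilon$, the part of $w^\pm$ on which $\pm y\le0$ has norm $O(\epsilon)$.

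In both cases one of $w^\pm$ has norm $o(1)$. $\square$

*Proof of Lemma 4.1.* Let $a\in\mathcal G_i$. By Lemmas 4.3 and 3.3, in each unit interval $\Theta_i(\ell)$ is covered by $N_i^{3b+9}$ intervals of length $2\rho_i$. By (4.1) and (Hii), Lemma 3.4 applies to the sites that are not $i$-regular. Lemma 3.2, with $\Gamma=N_i^{10\tau}$ and $\eta=\eta_{i+1}$, then gives (3.2) at level $i+1$. Here we use that
$$N_{i+1}^{b+2}N_i^{10\tau}\eta_{i+1}^{-1}\le N_{i+1}^{10\tau}$$
and that $s$ is large. $\square$

## 5. Proof of the Theorems

### 5.1 The Newton scheme

**Lemma 5.1.** *For $a\in\mathcal G_{i-1}$, there are approximations satisfying (Hi) and (Hii) up to $r=r_i$.*

*Proof.* (Hi) holds for $r=1$. Given the approximation with index $r$, apply Lemma 4.2(ii) to $f=-F(u^{(r)},\omega^{(r)})$, and add $(h,\dot\omega)$. Since $\kappa$ is small, the powers of $K_{r+1}$ that occur are at most $d_r^{-1/5}$. This gives (Hii), and hence (3.1). The new error is at most
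$$C\epsilon\|h\|_*^2+CK_{r+1}|\dot\omega|\,\|h\|_*+e^{-K_r^{1/3}}\le\epsilon^{2.5}d_r^{9/5}+e^{-K_r^{1/3}}\le\epsilon^{1.9}d_{r+1}.$$
The steps from $r_{i-1}$ to $r_i$ use Lemma 4.1 only at levels below $i$. So the induction closes. $\square$

### 5.2 The measure estimates

**Lemma 5.2.** *The set $\mathcal G_{i-1}\setminus\mathcal G_i$ has outer measure at most $N_i^{-1}$.*

*Proof.* Write $N=N_i$ and $\rho=\rho_i$. Let $(u,\omega)(a)$ be the approximation with index $r_i$.

(a) *Dependence on $a$.* Put $v=u-u^{(1)}$ and $\zeta=\omega-\omega^{(1)}$. Let $\Delta$ denote differences between two points of $\mathcal G_{i-1}$.

At fixed $(v,\zeta)$, changing $a$ changes $F$ by $O(\epsilon^{7/4}|\Delta a|)$ in the norm $|\cdot|_{\tau_1}$. The terms that are quadratic in $(\Delta v,\Delta\zeta)$ are $O(\epsilon^{3/4})(\epsilon|\Delta v|_0+|\Delta\zeta|)$. So Lemma 4.2(i) and (Hi) give
$$\epsilon|\Delta v|_0+|\Delta\zeta|\le\epsilon^{3/2}|\Delta a|+N^{-s}.$$
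Since $\Omega$ is bi-Lipschitz, it follows that
$$\epsilon|\Delta a|+\epsilon\|\Delta W\|\le C|\Delta\omega|+CN^{-s}.\tag{5.1}$$

The values of $\omega$ lie in a ball of radius $C\epsilon$. Given $n\ne0$, cover this ball by $C(\epsilon/\rho)^{b-1}$ tubes of width $\rho$, parallel to $n$. Suppose that a set of amplitudes has at most $q$ frequencies in each tube that are $10\rho$-separated. By (5.1), this set has outer measure at most $Cq\rho/\epsilon$.

This applies with $q=O(1)$ to each inequality $|n\cdot\omega-l|\le3\rho$, $l\in\mathbb Z$. That handles (4.1), and also (4.2) when $\theta$ and $\theta'$ are both neutral.

(b) *Neither $\theta$ nor $\theta'$ is neutral.* Fix $n$ and the two labels. Confine $\theta$, $\theta'$ and $\omega$ to fixed sets of diameter $N^{-2b-6}$. The labels are $O(N_{i+2})$, so there are at most $N_{i+2}^{C(b)}$ such choices.

Take amplitudes violating (4.2), indexed by $j$, whose frequencies lie in one tube and are $10\rho$-separated. Let $w_j$ and $w_j'$ be the definite vectors given by Lemma 4.3. For two of these amplitudes, $\Delta\theta-\Delta\theta'=n\cdot\Delta\omega+O(\rho)$. Hence
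$$\max(|\Delta\theta|,|\Delta\theta'|)\ge c|n|\,|\Delta\omega| .$$
By self-adjointness and (5.1),
$$|\Delta\theta|\,|\langle\sigma w_j,w_k\rangle|\le4\eta_i+CN|\Delta\omega|,$$
and the same holds for the primed quantities. Therefore, for $j\ne k$,
$$\big|\langle(\sigma\otimes\sigma)(w_j\otimes w_j'),\,w_k\otimes w_k'\rangle\big|\le CN/|n|\le N^{-2b-5}.$$
By Lemma 3.3(i), these tensor products lie within $CN^{-2b-5}$ of one space of dimension at most $N^{2b+4}$. So $(\ast)$ gives $q\le N^{2b+4}$.

(c) *Exactly one of $\theta,\theta'$ is neutral.* The other then equals $n'\cdot\omega+O(\rho)$, with $|n|/2\le|n'|\le2|n|$. The argument in (b) applies with tubes parallel to $n'$, and without tensor products.

The total outer measure is at most $N_{i+2}^{C(b)}N^{-\tau/3}\le N^{-1}$. $\square$

### 5.3 Conclusion

*Proof of Theorems 1 and 2.* By Proposition 3.1 and Lemma 5.2, $\bigcap_i\mathcal G_i$ contains a compact set whose complement in $\mathcal Q$ has measure $o(1)$ as $\epsilon\to0$.

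For $a$ in this set, the approximations converge to a solution of $F=0$ that satisfies (3.1). The numbers $d_r$ decay faster than every power of $K_r$, so the solution is $C^\infty$ in $\varphi$ with values in $X^0$. Elliptic regularity, applied to the equation, makes it smooth on $\mathbb T^b\times M$. By (4.1) and (Hii), $n\cdot\omega\notin\mathbb Z$ for all $n\ne0$. So the frequencies remain rationally independent when the integer added to $V$ is removed.

Finitely many cubes $\mathcal Q$ cover a subset of $(0,1]^b$ of measure at least $1-\epsilon'/2$. This follows from Lemma 2.3(iv) in Case 1, and from Lemma 2.2 in Case 2. Undoing the rescaling gives a remainder $O(\delta\epsilon^{3/4})=O(\delta^{5/2})$. $\square$
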